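\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\mathrm G}
\renewcommand{\H}{\mathrm H}
\newcommand{\Z}{\mathrm Z}
\newcommand{\LL}{\mathrm L}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PO}{\mathrm{PO}}
\renewcommand{\gg}{\mathfrak g}
\newcommand{\gh}{\mathfrak h}
\newcommand{\gz}{\mathfrak z}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gu}{\mathfrak u}
\newcommand{\gee}{\mathfrak e}
\newcommand{\gf}{\mathfrak f}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\gsl}{\mathfrak{sl}}
\newcommand{\gsp}{\mathfrak{sp}}
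\newcommand{\gp}{\mathfrak p}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\title[Higher higher Teichm\"uller spaces]{Higher higher Teichm\"uller spaces in Hermitian and exceptional Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be an absolutely simple adjoint real Lie group of real rank at least two, not of type $\mathrm{SL}(3,\R)$, $\mathrm G_{2(2)}$, $\mathrm{SL}(n,\HH)$, $\mathrm{Sp}(m,n)$ or $\mathrm E_{6(-26)}$. We show that, for a suitable cocompact lattice $\Gamma$ in $\Spin_0(p,1)$ with $p\geq3$, the space $\Hom(\Gamma,\G)$ has a connected component which consists of discrete and faithful representations and is non-compact modulo conjugation. In particular, closed hyperbolic manifolds of dimension at least three have higher Teichm\"uller spaces in the real symplectic groups and in groups of type $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$ and $\mathrm E_8$. The main tool is a vanishing theorem for cohomology with spinor coefficients.
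\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group and let $\G$ be a simple Lie group of real rank at least two. A connected component of $\Hom(\Gamma,\G)$ may consist entirely of discrete and faithful representations without being a single conjugacy class. For surface groups, such components give the higher Teichm\"uller spaces. They exist when $\G$ is split, Hermitian, locally isomorphic to $\SO(m,n)$, or has restricted root system $\mathrm F_4$ (see \cite{Wie} and the introduction of \cite{BK}).

Wienhard \cite[\S14]{Wie} posed the problem of understanding when such components exist for manifolds of dimension at least three and for more general hyperbolic groups. Beyrer and Kassel \cite{BK} call them \emph{higher higher Teichm\"uller spaces}. Examples were found in $\mathrm{PGL}(n,\R)$ by Benoist \cite{Ben}, in $\PO(n,2)$ by Barbot \cite{Bar}, and in all the groups $\PO(m,n)$ of higher rank by Beyrer and Kassel \cite{BK}. For other simple targets, the results we know of concern representations which are rigid, or which deform only through a compact centralizer (see e.g.~\cite{KKP,Kli,KM}).

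It is therefore natural to ask whether the remaining groups of higher Teichm\"uller theory, such as the symplectic and the exceptional ones, also occur in higher dimension. We show that they do, with the possible exception of $\mathrm{SL}(3,\R)$ and $\mathrm G_{2(2)}$.

\begin{theorem}\label{Main}
Let $\G$ be a connected Lie group with trivial center whose Lie algebra $\gg$ is absolutely simple, has real rank at least two, and is not isomorphic to
\[
\gsl(3,\R),\quad \gg_{2(2)},\quad \gsl(n,\HH),\quad \gsp(m,n),\quad \gee_{6(-26)}.
\]
Then, there exist an integer $p\geq3$, a cocompact lattice $\Gamma\subset\Spin_0(p,1)$ and a connected component $\cX$ of $\Hom(\Gamma,\G)$ such that
\begin{enumerate}[\rm i)]
\item every $\rho\in\cX$ is discrete and faithful;
\item for some $\gamma\in\Gamma$, the spectral radius of $\Ad\rho(\gamma)$ is unbounded on $\cX$.
\end{enumerate}
Moreover, $\Gamma$ can be chosen to be the fundamental group of a closed hyperbolic $p$-manifold, except possibly when $\gg$ is $\su(m,n)$ with $m,n\geq3$, $\so^*(2n)$ with $n\geq6$, $\gee_{6(6)}$, $\gee_{7(7)}$ or $\gee_{7(-25)}$.
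\end{theorem}

Point ii) shows that $\cX$ is not rigid, even up to deformations through a compact centralizer. The following special case gives one manifold for all the real forms with restricted root system $\mathrm F_4$.

\begin{corollary}\label{Cor}
Let $N$ be a closed spin hyperbolic $4$-manifold containing a closed embedded totally geodesic hypersurface. If $\gg$ is one of $\gf_{4(4)}$, $\gee_{6(2)}$, $\gee_{7(-5)}$, $\gee_{8(-24)}$ or $\su(2,n)$ with $n\geq2$, then $\Hom(\pi_1(N),\G)$ has a connected component satisfying {\rm i)} and {\rm ii)}.
\end{corollary}

The proof describes $\cX$ completely. We find a subalgebra $\so(p,q)\subseteq\gg$ such that $\gg$ is the sum of this subalgebra, its centralizer and a number of spin modules. We then show that a Beyrer--Kassel component for $\Spin_0(p,q)$ acquires no new deformations in $\G$, apart from those in the centralizer. This is reminiscent of maximal representations of surface groups in groups which are not of tube type \cite{BIW}. It requires the vanishing of the first cohomology with spinor coefficients at \emph{every} point of the component. At the lattice itself, this is a case of Raghunathan's theorem \cite{Rag}. At the other points there is no locally symmetric space to work with, and we use instead an integral identity in the spirit of Witten's proof of the positive energy theorem \cite{Wit}, see Theorem \ref{Van}.

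Our components contain no Zariski dense representations unless $\gg\cong\so(p,q)$. We make no claim about the Lie algebras excluded in Theorem \ref{Main}.

Section \ref{Prelim} collects what we need about representations in $\Spin_0(p,q)$. Theorem \ref{Main} and Corollary \ref{Cor} are proved in Section \ref{Proof}.

\subsection*{Notation}
The space $\R^{p,q}$ carries a scalar product $\langle\cdot,\cdot\rangle$ with $p$ positive and $q$ negative directions. Its Clifford algebra is defined by $vw+wv=2\langle v,w\rangle$, and $S$ is an irreducible complex module for it. As a representation of the connected group $\Spin_0(p,q)$, it is the spin module if $p+q$ is odd, and the sum $S^+\oplus S^-$ of the half-spin modules if $p+q$ is even. Real hyperbolic $p$-space is denoted by $\mathbf H^p\subset\R^{p,1}$.

\section{Preliminaries}\label{Prelim}

Let $p\geq3$ and $q\geq2$, put $\H=\Spin_0(p,q)$, and let $\Gamma$ be a cocompact lattice in $\Spin_0(p,1)\subset\H$. We denote by $\cT$ the connected component of the inclusion in $\Hom(\Gamma,\H)$. For $\tau\in\cT$, we write $\bar\tau$ for the induced representation in $\PO(p,q)$.

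The pseudo-hyperbolic space $\mathbf H^{p,q-1}$ is the space of negative lines in $\R^{p,q}$. A submanifold is \emph{spacelike} if its induced metric is positive definite. We use the following facts about $\mathbf H^{p,q-1}$-convex cocompact representations in $\PO(p,q)$. By definition, these have finite kernel and discrete image, and the representation induced by the inclusion of $\Gamma$ is one of them. For a word hyperbolic group of virtual cohomological dimension $p$, they form a union of connected components of the space of representations \cite[Thm.~1.3]{BK}. If the boundary of the group is a $(p-1)$-sphere, each of them acts properly discontinuously and cocompactly on a smooth connected spacelike $p$-submanifold of $\mathbf H^{p,q-1}$ \cite[Cor.~1.1]{SST}.

\begin{lemma}\label{Space}
Let $\tau\in\cT$. Then
\begin{enumerate}[\rm i)]
\item $\bar\tau$ has discrete image and $\ker\bar\tau\subseteq\{\pm1\}$. If $-1\in\Gamma$, then $\tau(-1)=-1$;
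\item a finite index subgroup of $\Gamma$ acts through $\tau$ freely, properly discontinuously and cocompactly on a connected spacelike $p$-submanifold of $\R^{p,q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The representation $\bar\tau$ is convex cocompact by the facts above. Its kernel is a finite normal subgroup of $\Gamma$, so it acts trivially on $\mathbf H^p$ and lies in $\{\pm1\}$. If $-1\in\Gamma$, the trace of the involution $\tau(-1)$ on $S$ is an integer depending continuously on $\tau$. It is then equal to $-\dim S$, and i) follows.

The preimage in the quadric $\{\langle v,v\rangle=-1\}$ of the invariant spacelike submanifold has at most two components, and $\Gamma$ acts on it properly discontinuously and cocompactly. For ii), we take a torsion-free subgroup of finite index preserving one component.
\end{proof}

We say that $\Gamma$ \emph{has walls} if it preserves a non-empty locally finite family of pairwise disjoint hyperplanes of $\mathbf H^p$. In this case, the bending construction of Johnson and Millson \cite{JM} produces deformations. We give the details, as $\Gamma$ may have torsion and may exchange the two sides of a wall.

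\begin{lemma}\label{Bend}
If $\Gamma$ has walls, there is $\gamma\in\Gamma$ such that the spectral radius of $\Ad\tau(\gamma)$ on $\so(p,q)$ is unbounded for $\tau\in\cT$.
\end{lemma}
\begin{proof}
Fix $e\perp\R^{p,1}$ with $\langle e,e\rangle=-1$. Given a unit normal $n\in\R^{p,1}$ to a wall, let $X_n\in\so(p,q)$ exchange $n$ and $e$ and vanish on their orthogonal complement. Then $X_{-n}=-X_n$ and $\Ad(\gamma)X_n=X_{\gamma n}$ for $\gamma\in\Gamma$. If $x,y\in\mathbf H^p$ lie on no wall, put
\[
c_t(x,y)=\exp(tX_{n_1})\cdots\exp(tX_{n_k})\in\H,
\]
where $n_1,\dots,n_k$ are the forward unit normals of the walls crossed, in this order, by the segment from $x$ to $y$. The graph dual to the walls is a tree, so $c_t(x,z)=c_t(x,y)c_t(y,z)$. Also, $c_t(\gamma x,\gamma y)=\gamma c_t(x,y)\gamma^{-1}$. Hence, for a base point $o$, the formula $\tau_t(\gamma)=c_t(o,\gamma o)\gamma$ defines a path in $\cT$.

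The pairs of endpoints of axes of elements of $\Gamma$ are dense among all pairs of points at infinity. Thus we can choose $\gamma$ whose axis crosses a wall, and we take $o$ on this axis. Let $n_1,\dots,n_k$, $k\geq1$, be the normals met between $o$ and $\gamma o$, and let $n_{k+1}=\gamma n_1$. The corresponding forward half-spaces are nested, so $\langle n_i,n_{i+1}\rangle\geq1$. As $t\to+\infty$, the endomorphism $\mathrm e^{-t}\exp(tX_n)$ of $\R^{p,q}$ tends to $v\mapsto\frac12\langle v,n-e\rangle(n+e)$. Therefore
\[
\lim_{t\to+\infty}\mathrm e^{-kt}\tr_{\R^{p,q}}\tau_t(\gamma)=\prod_{i=1}^k\frac{\langle n_i,n_{i+1}\rangle+1}{2}\geq1.
\]
The spectral radius of $\tau_t(\gamma)$ on $\R^{p,q}$ is then unbounded. The second largest modulus of an eigenvalue is at least $1$, so the same is true on $\Lambda^2\R^{p,q}\cong\so(p,q)$.
\end{proof}

Now, let $\gg$ be a real simple Lie algebra and let $\G=\Aut(\gg)_0$. We call a subalgebra $\gh\cong\so(p,q)$ \emph{spinorial} if there is an $\gh$-invariant decomposition
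\[
\gg=\gh\oplus\gz\oplus\gm,
\]
where $\gz$ is the centralizer of $\gh$ and $\gm^\C$ is a sum of spin or half-spin modules. Then $\H$ acts on each summand, and we get a homomorphism $\iota:\H\to\G$. The element $\sigma=\iota(-1)$ acts as $1$ on $\gh\oplus\gz$ and as $-1$ on $\gm$.

Let $\Z$ and $\LL$ be the identity components of the centralizers in $\G$ of $\iota(\H)$ and of $\sigma$. Their Lie algebras are $\gz$ and $\gh\oplus\gz$, and both groups preserve $\gm$. The homomorphism
\[
\pi:\H\times\Z\to\LL,\qquad \pi(h,z)=\iota(h)z,
\]
is a finite covering, because $\pi(h,z)=1$ forces $h$ to lie in the finite center of $\H$.

\section{Proof of the Main Theorem}\label{Proof}

We first prove the vanishing theorem and deduce that a spinorial subalgebra gives a connected component of $\Hom(\Gamma,\G)$. We then go through the simple Lie algebras, treating separately the cases of compact and non-compact $\Z$.

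\subsection{Cohomology with spinor coefficients}
In the next statement, $\Gamma$ need not be a lattice.

\begin{theorem}\label{Van}
Let a group $\Gamma$ act freely, properly discontinuously and cocompactly on a connected manifold $\Sigma$ of dimension $p\geq3$. Let $\tau:\Gamma\to\Spin_0(p,q)$ be a representation admitting an equivariant spacelike immersion $f:\Sigma\to\R^{p,q}$. Then, for every finite-dimensional unitary representation $U$ of $\Gamma$,
\[
H^0(\Gamma,S\otimes U)=H^1(\Gamma,S\otimes U)=0.
\]
\end{theorem}
\begin{proof}
We start with some linear algebra. Let $\epsilon_1,\dots,\epsilon_{p+q}$ be an orthonormal basis of $\R^{p,q}$ whose first $p$ vectors span a positive subspace $P_0$. These vectors generate a finite group, so they are unitary for some positive definite Hermitian product $(\cdot,\cdot)_0$ on $S$. Thus $\epsilon_i$ is self-adjoint for $i\leq p$ and skew-adjoint for $i>p$. Define a sesquilinear form on $S$ by
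\[
b(s,t)=(\epsilon_1\cdots\epsilon_p\,s,t)_0.
\]
Checking on the basis, we see that $b(vs,t)=(-1)^{p-1}b(s,vt)$ for all $v\in\R^{p,q}$. It follows that $b(vws,t)=-b(s,vwt)$ when $v\perp w$, so $b$ is $\H$-invariant.

Every positive $p$-plane has the form $P=hP_0$ with $h\in\H$. The stabilizer of $P_0$ is connected, so $P$ inherits an orientation. If $e_1,\dots,e_p$ is an oriented orthonormal basis of $P$, then $\omega_P=e_1\cdots e_p$ equals $h\,\epsilon_1\cdots\epsilon_p\,h^{-1}$, and $\omega_P^2=\kappa$, where $\kappa=(-1)^{p(p-1)/2}$. The form
\[
(s,t)_P=b(\omega_P^{-1}s,t)=(h^{-1}s,h^{-1}t)_0
\]
is a positive definite Hermitian product. It depends equivariantly on $P$, and the unit vectors of $P$ are self-adjoint and unitary for it.

Let $M=\Gamma\backslash\Sigma$ and let $E\to M$ be the flat bundle with fiber $S\otimes U$. As $\pi_1(M)$ surjects onto $\Gamma$, it is enough to show that $H^0(M,E)=H^1(M,E)=0$. The differential of $f$ identifies each tangent space of $\Sigma$ with a positive $p$-plane. This gives $M$ a Riemannian metric and an orientation, and it gives $E$ a Hermitian metric $(\cdot,\cdot)$, which need not be parallel. On the other hand, $b$ and the product on $U$ define a parallel sesquilinear form on $E$, again denoted by $b$. If $e_1,\dots,e_p$ is a local oriented orthonormal frame and $\omega=e_1\cdots e_p$, then
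\begin{equation}\label{bomega}
b(\omega s,t)=\kappa\,(s,t).
\end{equation}

Clifford multiplication by $f$ is a global section of the flat bundle $\End(E)$. Let $\theta=df=\sum_ie^i\otimes e_i$. Its powers are
\[
\theta^k=k!\sum_{|I|=k}e^I\otimes e_I,
\]
where $I$ runs over increasing multi-indices and $e_I$ is the Clifford product. They are exact for $k\geq1$, since $\theta^k=d(f\theta^{k-1})$.

If $s$ is a parallel section of $E$, then $b(\theta^ps,s)=p!\,\kappa|s|^2\vol$ is exact. By Stokes' theorem $s=0$, that is, $H^0(M,E)=0$.

Next, let $a=\sum_ie^i\otimes a_i$ be a $1$-form with values in $E$, and put $c(a)=\sum_ie_ia_i$. If $i\neq j$ and $I$ is the complement of $\{i,j\}$, then $e^I\wedge e^i\wedge e^j=\pm\vol$ and $e_I=\pm\omega e_je_i$, with the same sign. Using \eqref{bomega}, we obtain
\[
\begin{split}
b(\theta^{p-2}\wedge a,a)&=(p-2)!\sum_{I,i,j}b(e_Ia_i,a_j)\,e^I\wedge e^i\wedge e^j\\
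&=(p-2)!\,\kappa\sum_{i\neq j}(e_ia_i,e_ja_j)\,\vol
=(p-2)!\,\kappa\left(|c(a)|^2-|a|^2\right)\vol.
\end{split}
\]
When $a$ is closed, the left hand side is exact, because $p-2\geq1$. Therefore
\begin{equation}\label{Energy}
\int_M|c(a)|^2\,\vol=\int_M|a|^2\,\vol\qquad\text{whenever } da=0.
\end{equation}

Consider the operator $Ds=c(ds)$ on sections of $E$. Its symbol is Clifford multiplication by tangent vectors, which is self-adjoint and invertible for non-zero vectors. Hence $D$ is elliptic and its formal adjoint differs from $-D$ by an operator of order zero. In particular, $D$ has index zero. If $Ds=0$, then $ds=0$ by \eqref{Energy}, and so $s=0$. Thus $D$ is surjective. Given a closed form $a$, we can then solve $Ds=c(a)$. Applying \eqref{Energy} to $a-ds$ gives $a=ds$, whence $H^1(M,E)=0$.
\end{proof}

\subsection{The connected component}
We return to the setting of Section \ref{Prelim}, with a spinorial subalgebra $\gh\subseteq\gg$. Let $\cU$ be the connected component of the trivial representation in $\Hom(\Gamma,\Z)$, and put
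\[
\cY=\{\pi\circ(\tau,\chi)\mid\tau\in\cT,\ \chi\in\cU\},\qquad \cX=\{g\rho g^{-1}\mid g\in\G,\ \rho\in\cY\}.
\]
The set $\cX$ is connected. The set $\cY$ is invariant under conjugation by $\LL$, and it is closed in $\Hom(\Gamma,\G)$ because $\pi$ is proper.

\begin{proposition}\label{Comp}
Assume that $\Z$ is compact or that $H^1(\Gamma,\R)=0$. Then $\cX$ is a connected component of $\Hom(\Gamma,\G)$. If, in addition, $\gm\neq0$ or $\Gamma$ is torsion-free, then every element of $\cX$ is discrete and faithful.
\end{proposition}
\begin{proof}
If $H^1(\Gamma,\R)=0$, then $H^1(\Gamma,\gz)=0$ for the trivial action, and $\cU$ is a point by Weil's rigidity theorem \cite{Wei}. Under either assumption, the elements of $\cU$ therefore take values in a compact subgroup of $\Z$. So, for $\rho=\pi\circ(\tau,\chi)\in\cY$, the $\Gamma$-module $\gm^\C$ is a direct summand of $S\otimes U$ for some unitary representation $U$. Restriction to a subgroup of finite index is injective in cohomology. Lemma \ref{Space} and Theorem \ref{Van} then give
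\begin{equation}\label{H1m}
H^1(\Gamma,\gm_{\Ad\rho})=0\qquad\text{for all }\rho\in\cY.
\end{equation}
We fix a finite symmetric generating set $A$ of $\Gamma$.

\smallskip
\emph{The set $\cX$ is open.} This is a relative form of Weil's argument. Let $\rho_n\to\rho=\pi\circ(\tau,\chi)\in\cY$. For large $n$ and $a\in A$, we can write uniquely
\[
\rho_n(a)=\exp(Y_n(a))\,l_n(a),
\]
with $Y_n\in\gm^A$ small and $l_n(a)\in\LL$ close to $\rho(a)$. At $\rho$, conjugation by $\exp X$ with $X\in\gm$ changes the coordinate $Y$ to first order by $(X-\Ad\rho(a)X)_{a\in A}$. Let $B\subseteq\gm^A$ be the space of these vectors. By the implicit function theorem, after conjugating $\rho_n$ by elements tending to the identity, we may suppose that $Y_n$ is orthogonal to $B$ for a fixed Euclidean product.

Suppose that $Y_n\neq0$ along a subsequence. We may assume that $Y_n/|Y_n|$ converges. Let $\rho_n'=\sigma\rho_n\sigma^{-1}$, which also tends to $\rho$, and put $c_n(\gamma)=\rho_n(\gamma)\rho_n'(\gamma)^{-1}$. We have
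\[
c_n(a)=\exp(2Y_n(a)),\qquad c_n(\gamma\delta)=c_n(\gamma)\,\rho_n'(\gamma)c_n(\delta)\rho'_n(\gamma)^{-1}.
\]
By induction on the word length, $u(\gamma)=\lim_n\log c_n(\gamma)/(2|Y_n|)$ exists for every $\gamma$, and $u$ is a cocycle with values in $\gm$. Its restriction to $A$ is a unit vector orthogonal to $B$. This contradicts \eqref{H1m}.

Thus $\rho_n(\Gamma)\subset\LL$ for large $n$. Since $\pi$ is a covering and $\Gamma$ is finitely presented, the $\rho_n$ lift to representations in $\H\times\Z$ converging to $(\tau,\chi)$. The real analytic set $\Hom(\Gamma,\H\times\Z)$ is locally connected, so these lifts eventually lie in $\cT\times\cU$.

\smallskip
\emph{The set $\cX$ is closed.} Choose a Cartan involution of $\gg$ commuting with $\sigma$. It defines a Euclidean norm on $\End(\gg)^A$ which is invariant under conjugation by $\sigma$, and $\Hom(\Gamma,\G)$ is a closed $\G$-invariant subset of this space. A vector is called minimal if it is a shortest vector of its $\G$-orbit. We use three results of Richardson and Slodowy \cite{RS}:
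\begin{enumerate}[\rm a)]
\item a vector is minimal if and only if it is a critical point of the squared norm on its orbit, and in this case the orbit is closed;
\item the closure of every orbit contains exactly one closed orbit;
\item the quotient space obtained by identifying vectors with the same closed orbit is Hausdorff.
\end{enumerate}

Let $g_n\rho_ng_n^{-1}\to\rho$, with $g_n\in\G$ and $\rho_n\in\cY$. Let $\mu_n\in\cY$ be a shortest vector in the closure of the $\LL$-orbit of $\rho_n$. The derivative at $\mu_n$ of the squared norm along the $\G$-orbit is a linear form on $\gg$ which vanishes on $\gh\oplus\gz$. It is $\sigma$-invariant, as $\sigma$ fixes $\mu_n$, so it vanishes on $\gm$ too. Hence $\mu_n$ is minimal. By a) and b), it is a shortest vector in the closure of the $\G$-orbit of $\rho_n$. In particular, the sequence $\mu_n$ is bounded, and a subsequence converges to a minimal vector $\mu\in\cY$.

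By c), the points $\rho$ and $\mu$ have the same image in the quotient. The orbit of $\mu$ is closed, so $\mu$ lies in the closure of the orbit of $\rho$. As $\cX$ is open, invariant and contains $\mu$, it contains $\rho$.

\smallskip
\emph{Discreteness and faithfulness.} Let $\rho=\pi\circ(\tau,\chi)\in\cY$. Its image is discrete by Lemma \ref{Space} and the properness of $\pi$. If $\rho(\gamma)=1$, then $\tau(\gamma)$ is central, so $\gamma\in\ker\bar\tau\subseteq\{\pm1\}$. Suppose that $-1\in\Gamma$. Then $\tau(-1)=-1$, and $\chi(-1)=1$ because the trace of $\Ad\chi(-1)$ is constant on $\cU$. Hence $\rho(-1)=\sigma$, which is not the identity when $\gm\neq0$.
\end{proof}

By Proposition \ref{Comp} and Lemma \ref{Bend}, it remains to find, for each $\gg$ in Theorem \ref{Main}, a spinorial subalgebra and a suitable lattice with walls. The subalgebras are listed in Tables \ref{T1} and \ref{T2}.

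For the classical algebras, they are the block embeddings of
\[
\gsl(4,\R)\cong\so(3,3),\quad \gsp(4,\R)\cong\so(3,2),\quad \su(2,2)\cong\so(4,2),\quad \so^*(8)\cong\so(6,2).
\]
Here $\gm$ consists of the off-diagonal blocks, so $\gm^\C$ is a sum of copies of the standard module and of its dual. Under the isomorphisms above, these are spin or half-spin modules. In the last case, this holds because the standard module of $\so^*(8)$ is quaternionic, while the vector module of $\so(6,2)$ is real.

For the exceptional algebras, $(\gg,\gh\oplus\gz)$ is a symmetric pair in Berger's list \cite{Ber}. Its complexification is one of
\[
(\gf_4,\so(9)),\quad(\gee_6,\so(10)\oplus\C),\quad(\gee_7,\so(12)\oplus\gsl(2)),\quad(\gee_8,\so(16)),
\]
whose isotropy modules are the ones displayed. In view of the four isomorphisms above, the two tables contain every Lie algebra allowed in Theorem \ref{Main}.

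\subsection{Case $\Z$ compact}\label{CaseC}

\begin{table}[ht]
\centering
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
n.&$\gg$&$(p,q)$&$\gz$&$\gm^\C$\\ \hline\hline
1&$\so(m,n)$, $m\geq3$, $n\geq2$&$(m,n)$&$0$&$0$\\ \hline
2&$\su(2,n)$, $n\geq3$&$(4,2)$&$\gu(n-2)$&$(n-2)(S^+\oplus S^-)$\\ \hline
3&$\so^*(10)$&$(6,2)$&$\gu(1)$&$2S^+$\\ \hline
4&$\gf_{4(4)}$&$(4,5)$&$0$&$S$\\ \hline
5&$\gee_{6(2)}$&$(4,6)$&$\gu(1)$&$S^+\oplus S^-$\\ \hline
6&$\gee_{6(-14)}$&$(8,2)$&$\gu(1)$&$S^+\oplus S^-$\\ \hline
7&$\gee_{7(-5)}$&$(4,8)$&$\su(2)$&$2S^+$\\ \hline
8&$\gee_{8(8)}$&$(8,8)$&$0$&$S^+$\\ \hline
9&$\gee_{8(-24)}$&$(4,12)$&$0$&$S^+$\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Spinorial subalgebras $\so(p,q)\subseteq\gg$ with $\Z$ compact.}\label{T1}
\end{table}

For the algebras in Table \ref{T1}, any torsion-free cocompact lattice with walls will do. We construct a lattice $\Gamma_p$ with walls for each $p\geq3$, choosing it so that it also serves in the next case.

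For $p=3$, DeBlois \cite[Thm.~2]{DeB} showed that there are closed hyperbolic rational homology spheres containing a closed embedded totally geodesic surface. Orientable $3$-manifolds are spin, so the fundamental group of such a manifold lifts to a torsion-free lattice $\Gamma_3\subset\Spin_0(3,1)$. It has walls, and $H^1(\Gamma_3,\R)=0$.

Let $p\geq4$. Put $F=\mathbb Q(\sqrt5)\subset\R$, $\varepsilon=(1+\sqrt5)/2$ and $\cO=\mathbb Z[\varepsilon]$. The ideal $\gp=(\varepsilon+4)$ is a prime of norm $19$, and $-\varepsilon$ is a square modulo $\gp$. The Hamilton quaternion algebra $\mathcal D$ over $F$ splits at every finite place. Let $\mathcal M\subset\mathcal D$ be a maximal order containing $i,j,k$. We consider
\[
V=\mathcal D\oplus F^{p-3},\qquad \Lambda=\mathcal M\oplus\cO^{p-3},
\]
with the quadratic form
\[
Q(d,y_1,\dots,y_{p-3})=d\bar d+y_1^2+\dots+y_{p-4}^2-\varepsilon y_{p-3}^2 .
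\]
It has signature $(p,1)$, and its Galois conjugate is positive definite. The bilinear form $\beta(u,w)=Q(u+w)-Q(u)-Q(w)$ takes values in $\cO$ on $\Lambda$. Let $x=1\in\mathcal M$ and define
\[
\Delta=\{\gamma\in\SO_0(p,1)\mid \gamma\Lambda=\Lambda,\ \gamma x\equiv\pm x \bmod \gp\Lambda\}.
\]
This is an arithmetic lattice, and it is cocompact because $Q$ is anisotropic over $F$. We let $\Gamma_p$ be its preimage in $\Spin_0(p,1)$. The next lemma uses the congruence argument of Millson \cite{Mil}.

\begin{lemma}\label{Walls}
The lattice $\Gamma_p$ has walls.
\end{lemma}
\begin{proof}
The orbit $\Delta x$ lies in $\Lambda$ and its Galois conjugate is bounded. It is therefore closed and discrete in $\R^{p,1}$, and the hyperplanes $(\gamma x)^\perp$ form a locally finite family. Suppose that $x^\perp$ and $(\gamma x)^\perp$ meet in $\mathbf H^p$, and let $t=\beta(x,\gamma x)$. Both $t$ and its conjugate have absolute value at most $2$. For one choice of sign, $t\mp2$ lies in $\gp$, and its norm has absolute value at most $16<19$. Hence $t=\pm2$. The equality case of the Cauchy--Schwarz inequality for the conjugate form gives $\gamma x=\pm x$.
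\end{proof}

By Selberg's lemma, $\Gamma_p$ has a torsion-free subgroup of finite index, which still has walls. This proves Theorem \ref{Main} for the algebras in Table \ref{T1}.

Corollary \ref{Cor} follows as well. The spin structure lifts $\pi_1(N)$ to a torsion-free lattice in $\Spin_0(4,1)$, the hypersurface provides walls, and we use n.1, n.2, n.4, n.5, n.7 and n.9.

\subsection{Case $\Z$ non-compact}

\begin{table}[ht]
\centering
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
n.&$\gg$&$(p,q)$&$\gz$&$\gm^\C$\\ \hline\hline
10&$\gsl(n,\R)$, $n\geq5$&$(3,3)$&$\mathfrak{gl}(n-4,\R)$&$(n-4)(S^+\oplus S^-)$\\ \hline
11&$\gsp(2n,\R)$, $n\geq3$&$(3,2)$&$\gsp(2n-4,\R)$&$(2n-4)S$\\ \hline
12&$\su(m,n)$, $m,n\geq3$&$(4,2)$&$\gu(m-2,n-2)$&$(m+n-4)(S^+\oplus S^-)$\\ \hline
13&$\so^*(2n)$, $n\geq6$&$(6,2)$&$\so^*(2n-8)$&$(2n-8)S^+$\\ \hline
14&$\gee_{6(6)}$&$(5,5)$&$\R$&$S^+\oplus S^-$\\ \hline
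15&$\gee_{7(7)}$&$(6,6)$&$\gsl(2,\R)$&$2S^+$\\ \hline
16&$\gee_{7(-25)}$&$(10,2)$&$\gsl(2,\R)$&$2S^+$\\ \hline
\end{tabular}
\vspace{0.2cm}
\caption{Spinorial subalgebras $\so(p,q)\subset\gg$ with $\Z$ non-compact.}\label{T2}
\end{table}

In Table \ref{T2} we have $\gm\neq0$, and we need a lattice with walls and with $H^1(\Gamma,\R)=0$. The torsion-free lattice $\Gamma_3$ settles n.10 and n.11. For the other entries, we show that $H^1(\Gamma_p,\R)=0$ when $p\geq4$. The reason is that $\Delta$ reverses the coorientation of every rational hyperplane.

\begin{lemma}\label{Rev}
For every $y\in V$ with $Q(y)>0$, there is $\gamma\in\Delta$ such that $\gamma y=-y$.
\end{lemma}
\begin{proof}
At each finite place $v$, the lattice $\Lambda_v$ has an orthogonal summand $N_v$ isometric to $(M_2(\cO_v),\det)$. For $v\neq\gp$, we take $N_v=\mathcal M_v$. For $v=\gp$, we take the span of $i,j,k$ and of the last basis vector. Its form $\langle1,1,1,-\varepsilon\rangle$ is unimodular with square determinant, so it is of the required type. Note that $N_\gp\perp x$.

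Left and right multiplications by $\mathrm{SL}_2(\cO_v)$ are isometries of $N_v$, and they bring the component of $y$ in $N_v\otimes F_v$ to diagonal form. The off-diagonal matrices then give a hyperbolic plane in $N_v$ orthogonal to $y$. In particular, there are $u_v^\pm\in N_v\cap y^\perp$ with $Q(u_v^+)=1$ and $Q(u_v^-)=-\varepsilon$.

Let $W=y^\perp\subset V$. It has signature $(p-1,1)$ and its conjugate is positive definite, so it represents $1$ and $-\varepsilon$ at both real places too. By the Hasse--Minkowski theorem, there are $u^\pm\in W$ with $Q(u^+)=1$ and $Q(u^-)=-\varepsilon$. Writing $r_u$ for the reflection in $u$, we put
\[
\delta_0=\begin{cases}r_{u^-}&\text{if $p$ is even},\\ r_{u^-}r_{u^+}&\text{if $p$ is odd},\end{cases}
\]
and we define $\delta_v$ in the same way from $u_v^\pm$.

Let $K_v$ be the open group of isometries of $\Lambda_v$, subject to the condition of fixing $x$ modulo $\gp\Lambda_\gp$ when $v=\gp$. Since $Q(u_v^\pm)$ are units and $N_\gp\perp x$, we have $\delta_v\in K_v$. Moreover, $\delta_0\in K_v$ for almost all $v$. The isometry $\delta_0^{-1}\delta_v$ of $W_v$ has determinant one and trivial spinor norm, so it comes from $\Spin(W)(F_v)$. The group $\Spin(W)$ is simply connected and its simple factors over $F$ are non-compact at the first real place. By strong approximation \cite[Thm.~7.12]{PR}, there is $g\in\Spin(W)(F)$ such that $\delta=\delta_0g$ lies in $K_v$ for every finite $v$.

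Thus $\delta$ preserves $\Lambda$, fixes $y$, and fixes $x$ modulo $\gp\Lambda$. Like $\delta_0$, it has determinant $(-1)^{p+1}$ and exchanges the two sheets of the hyperboloid in $\R^{p,1}$. Then $\gamma=-\delta$ belongs to $\Delta$ and sends $y$ to $-y$.
\end{proof}

\begin{proposition}\label{Betti}
For $p\geq4$, we have $H^1(\Gamma_p,\R)=0$.
\end{proposition}
\begin{proof}
Let $\Delta'\subset\Delta$ be a torsion-free principal congruence subgroup. Each $y\in V$ with $Q(y)>0$ defines a closed immersed totally geodesic hypersurface of $\Delta'\backslash\mathbf H^p$, cooriented by $y$. Let $[y]\in H^1(\Delta',\R)$ be its dual class. Bergeron, Millson and Moeglin \cite[Thm.~1.5]{BMM} proved that the cohomology in degree $n<p/3$ of a compact congruence hyperbolic $p$-manifold defined by a quadratic form is spanned by the classes of such totally geodesic submanifolds of codimension $n$. As $p\geq4$, the classes $[y]$ span $H^1(\Delta',\R)$.

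The finite group $\Delta/\Delta'$ acts on this space, with $\gamma[y]=[\gamma y]$ and $[-y]=-[y]$. By Lemma \ref{Rev}, the average of each $[y]$ over $\Delta/\Delta'$ is zero. Hence
\[
H^1(\Gamma_p,\R)=H^1(\Delta,\R)=H^1(\Delta',\R)^{\Delta/\Delta'}=0.\qedhere
\]
\end{proof}

By Lemma \ref{Walls} and Proposition \ref{Betti}, we can take $\Gamma=\Gamma_p$ in the entries n.12 to n.16. This completes the proof of Theorem \ref{Main}.

The theorem quoted from \cite{BMM} rests on Arthur's endoscopic classification, and its authors state it subject to the hypotheses of Arthur's book. It enters only in the entries n.12 to n.16. The assertions of Theorem \ref{Main} about closed manifolds, and Corollary \ref{Cor}, do not depend on it.

\end{document}
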